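\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbB}{\mathbb{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bv}[1]{[\![\,#1\,]\!]}
\newcommand{\sh}{\operatorname{\mathbf{sh}}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\Fin}{\mathrm{Fin}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\ZF}{\mathbf{ZF}}
\newcommand{\ZFC}{\mathbf{ZFC}}
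\newcommand{\AC}{\mathbf{AC}}
\newcommand{\ADC}{\mathbf{ADC}}
\newcommand{\PIT}{\mathbf{PIT}}
\newcommand{\NI}{\mathbf{NI}}

\begin{document}
\title{The Prime Ideal Theorem without Vitali sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Many uses of the Axiom of Choice in analysis, including the
construction of nonstandard universes, reduce to the Boolean Prime
Ideal Theorem $\PIT$. This principle yields nonmeasurable sets, which
raises the question whether it also yields the classical examples of
Vitali and Hamel. We show that it does not, even with Dependent
Choice. If $\ZF$ is consistent, then $\ZF+\ADC+\PIT$ has a model in
which there is no Vitali set and every additive map from a Banach space
to a normed space is continuous. We also show that $\PIT$ is consistent
with $\bbR$ being a countable union of countable sets, and that it does
not imply $\aleph_1\le 2^{\aleph_0}$. The proofs use generic
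ultrapowers, as do Hrbacek and Katz, here with an index set that is a group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Axiom of Choice ($\AC$) supplies analysis both with compactness
theorems and with counterexamples. The purpose of this paper is to show
that several of the oldest counterexamples cannot be obtained from the
compactness theorems.

\subsection{The Prime Ideal Theorem in analysis}

Over $\ZF$, the Boolean Prime Ideal Theorem ($\PIT$) is equivalent to
the statement that every proper filter on a set is included in an
ultrafilter. It implies the compactness theorem of first-order logic
and the Hahn--Banach Theorem; see Jech~\cite{J1}. Together with the
Axiom of Dependent Choice ($\ADC$) it supports a large part of
functional analysis. It also implies the existence of nonmeasurable
sets, and even the Banach--Tarski paradox (Pawlikowski~\cite{Pa}).

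A \emph{Vitali set} is a set of reals that meets each coset of $\bbQ$
in exactly one point. We consider the following questions.
\begin{itemize}
\item Does $\PIT$ imply that there is a Vitali set?
\item Does it imply that there is a Hamel basis of $\bbR$ over $\bbQ$,
or at least a discontinuous additive function on $\bbR$?
\item Does it imply that some uncountable set of reals can be
well-ordered?
\item Does it imply that $\bbR$ is not a countable union of countable
sets?
\end{itemize}
To our knowledge these questions have been open. They concern only sets
of reals, so permutation models give no information about them. The
basic model of $\PIT+\neg\AC$, due to Halpern and L\'evy~\cite{HL},
contains a Vitali set (Pincus and Prikry~\cite{PP}) and a Hamel basis
(Beriashvili, Schindler, Wu and Yu~\cite{BSWY}). Pincus~\cite{Pi}
showed that $\PIT+\ADC$ does not imply $\AC$.

Negative answers are known for certain consequences of $\PIT$.
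Di~Prisco and Todorcevic~\cite{DT} proved, using large cardinals, that
a nonprincipal ultrafilter on $\bbN$ does not yield a Vitali set.
Larson and Zapletal~\cite{LZ1} deduced that it does not yield a
discontinuous additive function either. Nor does it yield
$\aleph_1\le2^{\aleph_0}$; see Tachtsis~\cite{Ta}. The
monograph~\cite{LZ2} treats many individual consequences of $\PIT$ by
forcing over Solovay's model, and Kowalczyk and Zapletal~\cite{KZ} is a
recent contribution to the study of $\PIT$. Our concern is with the
full principle, for filters on arbitrary sets.

\subsection{Forcing the ultrafilter}

Our construction shares the use of a forced ultrafilter with the proof by Hrbacek and Katz~\cite{HK} that
infinitesimal analysis is conservative over $\ZF$. Building on
Enayat~\cite{En} and Spector~\cite{Sp}, they form an ultrapower by an
ultrafilter $\cU$ that is \emph{forced}, with large subsets of an index
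set $I$ as conditions. To obtain an element of the ultrapower it is
enough to have a nonempty set $q(i)$ of possible values for each
$i\in I$. Symmetries of the forcing show that the relevant conclusions
do not depend on $\cU$, and a Standard Part principle brings traces of
nonstandard objects back to the standard universe.

We use forcing to put ultrafilters into a model of $\ZF$. The index
set is a group, the conditions are certain syndetic subsets of it, and
the symmetries are the translations. The model $\fN$ is the resulting
symmetric extension. Given a filter in $\fN$, we let $q(i)$ be the set
of its possible completions as seen from the index $i$. Translations
act freely on $I$, so one can select from the sets $q(i)$
equivariantly. The selection is an element of the generic ultrapower,
and its standard part gives an ultrafilter that belongs to $\fN$.

The ground model satisfies $\AC$, so the equivariant selection takes
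the place of Spector's generic one. The additional ingredient is an
idempotent ultrafilter, in the sense of Ellis~\cite{El}, which is used
to define the conditions.

\subsection{Results}

Let $\Fin$ be the group of finite subsets of $\bbN$ under symmetric
difference $\triangle$. We write $a=^*b$ if $a\triangle b\in\Fin$, and
$\cP(\bbN)/\Fin$ for the set of equivalence classes. Consider the
statement

\medskip
$\NI$ (No Injection)\quad There is no one-to-one map of
$\cP(\bbN)/\Fin$ into $\bbR$.
\medskip

In $\ZF+\ADC$ it rules out Vitali sets, Hamel bases, discontinuous
additive functions, and unbounded linear operators defined on Banach
spaces (Section~\ref{analysis}). The first two questions are therefore
answered by our main theorem.

\bigskip
\textbf{Theorem A}\; \emph{If\/ $\ZF$ is consistent, then so is
$\ZF+\ADC+\PIT+\NI$.}
\bigskip

The other two questions have negative answers as well.

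\bigskip
\textbf{Theorem B}\; \emph{If\/ $\ZF$ is consistent, then so is
$\ZF+\PIT$ together with the statements that $\bbR$ is a countable
union of countable sets and that every well-orderable set of reals is
countable.}
\bigskip

With an inaccessible cardinal, the last statement can be combined with
Theorem~A.

\bigskip
\textbf{Theorem C}\; \emph{If\/ $\ZFC$ with an inaccessible cardinal is
consistent, then so is $\ZF+\ADC+\PIT+\NI$ together with the statement
that every well-orderable set of reals is countable. Starting from a
measurable cardinal, one can add that $\omega_1$ is measurable.}
\bigskip

The inaccessible cannot be omitted here, by the classical fact that a
regular $\omega_1$ which does not inject into $\bbR$ is inaccessible
in~$L$.

All three models are instances of one construction. In
Section~\ref{forcing} we prove that it gives $\PIT$ for every group.
Sections~\ref{modelA} and~\ref{collapse} choose the groups.

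\section{Analysis under $\NI$}\label{analysis}

The implications in this section are known. We include their short
proofs.

\begin{lemma}\label{vitali}
The theory $\ZF+\NI$ proves that there is no one-to-one map of\/
$\bbR/\bbQ$ into $\bbR$. In particular, there is no Vitali set.
\end{lemma}

\begin{proof}
Let $h(a)=\sum_{n\in a}1/(n+2)!$ for $a\subseteq\bbN$. It suffices to
show that $a=^*b$ iff $h(a)-h(b)\in\bbQ$, for then $h$ induces an
injection of $\cP(\bbN)/\Fin$ into $\bbR/\bbQ$. One direction is clear.
For the other, write $h(a)-h(b)=\sum_{n\ge2}\varepsilon_n/n!$ with
$\varepsilon_n\in\{-1,0,1\}$, and put
$t_m=m!\sum_{n>m}\varepsilon_n/n!$ for $m\ge1$. Then $|t_m|<1$, and
$t_m$ differs from $m!\,(h(a)-h(b))$ by an integer. If $h(a)-h(b)$ is
rational, then $t_m=0$ for all large $m$. Hence
$\varepsilon_{m+1}=(m+1)t_m-t_{m+1}=0$ for all large $m$.
\end{proof}

The idea of the next proof comes from Larson and Zapletal~\cite{LZ1}.

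\begin{proposition}\label{additive}
The theory $\ZF+\ADC+\NI$ proves that every additive map $f$ from a
Banach space to a normed space is continuous.
\end{proposition}

\begin{proof}
The map $f$ is $\bbQ$-linear, so it is continuous if it is bounded on
some ball about $0$. Suppose that it is bounded on none. By $\ADC$
there are vectors $x_n$ with
\[
\|x_n\|\le2^{-n}\quad\text{and}\quad
\|f(x_n)\|\ge n+\sum_{m<n}\|f(x_m)\|.
\]
Put $g(a)=f(\sum_{n\in a}x_n)$ for $a\subseteq\bbN$. If $a=^*b$ and
$a\ne b$, then $\|g(a)-g(b)\|\ge\max(a\triangle b)$. So for each $a$
only finitely many $b=^*a$ satisfy $\|g(b)\|\le\|g(a)\|$. It follows
that on each equivalence class $\|g\|$ attains its minimum, at finitely
many points. Assigning to the class the lexicographically least of
these points, we obtain an injection of $\cP(\bbN)/\Fin$ into
$\cP(\bbN)$. This contradicts $\NI$.
\end{proof}

\begin{corollary}
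The theory $\ZF+\ADC+\NI$ proves the following:
\begin{enumerate}
\item $\bbR$ has no Hamel basis over $\bbQ$.
\item The only automorphisms of the field $\bbC$ are the identity and
complex conjugation.
\item Every linear map from a Banach space to a normed space is
bounded.
\end{enumerate}
\end{corollary}

\begin{proof}
A coordinate function of a Hamel basis is additive and has range
$\bbQ$, so it is discontinuous. The maps in (2) and (3) are additive,
hence continuous.
\end{proof}

\section{Models of $\PIT$}\label{forcing}

Let $M$ be a countable transitive model of $\ZFC$. The arguments are
converted into relative consistency proofs in the usual way. We fix in
$M$ a group $\Gamma$ and a nonempty family $\cK$ of normal subgroups of
$\Gamma$ that is closed under finite intersections. From these data we
shall define a model $\fN$ of $\ZF$ and prove the following.

\begin{theorem}\label{general}
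For every choice of\/ $\Gamma$ and $\cK$, the model $\fN$ satisfies
$\PIT$.
\end{theorem}

\subsection{Forcing with syndetic sets}

This subsection takes place in $M$. The index set is $I=\Gamma$, and
$\Gamma$ acts on $I$ and on $\cP(I)$ by left translation. A subset of a
group is \emph{syndetic} if finitely many of its left translates cover
the group. The next lemma is standard in topological dynamics.

\begin{lemma}\label{retraction}
There is a Boolean homomorphism $\rho:\cP(I)\to\cP(I)$ such that, for
all $X\subseteq I$ and $\gamma\in\Gamma$,
\begin{enumerate}
\item $\rho(\gamma X)=\gamma\rho(X)$;
\item $\rho(\rho(X))=\rho(X)$;
\item $\rho(X)$ is empty or syndetic;
\item if $X$ is syndetic, then $\rho(X)\ne\emptyset$.
\end{enumerate}
\end{lemma}

\begin{proof}
The compact space $\beta\Gamma$ of ultrafilters on $\Gamma$ is a
semigroup under the operation
\[
X\in u\cdot v\iff\{\gamma\mid\gamma^{-1}X\in v\}\in u,
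\]
and each map $u\mapsto u\cdot v$ is continuous. It has a minimal left
ideal $J$, which is closed and contains an element $v$ with
$v\cdot v=v$; see Ellis~\cite{El} or Hindman and
Strauss~\cite[Chapters 2 and 4]{HS}. For each $w\in J$ we have
$\beta\Gamma\cdot w=J$, so the orbit $\Gamma\cdot w$ is dense in $J$.
Define
\[
\rho(X)=\{i\in I\mid i^{-1}X\in v\}=\{i\in I\mid X\in i\cdot v\}.
\]
This is a Boolean homomorphism because $v$ is an ultrafilter, and (1)
is immediate. The equation $v\cdot v=v$ says that $\rho(Y)\in v$ iff
$Y\in v$. Taking $Y=i^{-1}X$ and using (1), we get (2).

Suppose that $\rho(X)\neq\emptyset$. Then $\{w\in J\mid X\in w\}$ is a
nonempty open subset of $J$, so it meets every orbit. Thus every
$w\in J$ contains a left translate of $X$. By compactness there are
$\gamma_1,\dots,\gamma_m$ such that every $w\in J$ contains some
$\gamma_jX$. For $w=i\cdot v$ this means that
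$i\in\rho(\gamma_jX)=\gamma_j\rho(X)$, which proves~(3).

Finally, $\bigcup_{j\le m}\gamma_jX=I$ implies
$\bigcup_{j\le m}\gamma_j\rho(X)=\rho(I)=I$, and (4) follows.
\end{proof}

\begin{definition}
Let $\bbB$ be the range of $\rho$. The \emph{conditions} are the
nonempty members of $\bbB$, ordered by inclusion.
\end{definition}

The set $\bbB$ is a subalgebra of $\cP(I)$, so its \emph{finite} joins
and meets are unions and intersections. It is a complete Boolean
algebra, with $\bigvee S=\rho(\bigcup S)$. Indeed, $\rho(\bigcup S)$
includes $\rho(b)=b$ for each $b\in S$, and it is included in
$\rho(c)=c$ for each upper bound $c\in\bbB$ of $S$. By
Lemma~\ref{retraction}(1), $\Gamma$ acts on $\bbB$ by automorphisms.

We call an algebra $\cA$ of subsets of a group \emph{minimal} if it is
closed under left translations and its nonempty members are syndetic.
Every translation-invariant subalgebra of $\bbB$ is minimal. So is the
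algebra of preimages of the members of a minimal algebra under a
surjective group homomorphism. A set $D\subseteq\cA$ is \emph{predense
in} $\cA$ if every nonempty member of $\cA$ meets a member of $D$.

\begin{lemma}\label{predense}
If $\cA\subseteq\cP(I)$ is a minimal algebra and $D$ is predense in
$\cA$, then $\bigvee\{\rho(X)\mid X\in D\}=I$.
\end{lemma}

\begin{proof}
Otherwise some condition $b$ is disjoint from $\rho(X)$ for all
$X\in D$. Write $I=\gamma_1b\cup\dots\cup\gamma_mb$. Each
$\{\gamma_jX\mid X\in D\}$ is predense in $\cA$, so we can successively
choose $X_1,\dots,X_m\in D$ such that
$Y=\gamma_1X_1\cap\dots\cap\gamma_mX_m$ is nonempty. Then $Y$ is
syndetic and $\rho(Y)\ne\emptyset$. But
$\rho(Y)\subseteq\gamma_j\rho(X_j)$ is disjoint from $\gamma_jb$ for
every $j$, a contradiction.
\end{proof}

\subsection{The symmetric model}

We recall the construction of symmetric extensions
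(Jech~\cite[Section 5.2]{J1}). A \emph{name} is a function in $M$ from
a set of names to $\bbB$. The group acts on names by
$(\gamma\tau)(\gamma\sigma)=\gamma(\tau(\sigma))$, and it fixes the
canonical name $\check z$ of each $z\in M$. A name is
\emph{hereditarily symmetric} if it is fixed by some $K\in\cK$ and all
names in its domain are hereditarily symmetric. These names form a
$\Gamma$-invariant class $\HS$.

Let $G\subseteq\bbB$ be an $M$-generic filter. The value of a name is
$\tau^G=\{\sigma^G\mid\tau(\sigma)\in G\}$, and
\[
\fN=\{\tau^G\mid\tau\in\HS\}
\]
is a transitive model of $\ZF$ with $M\subseteq\fN\subseteq M[G]$. We
write $\bv{\phi}$ for the Boolean value of $\phi$ with quantifiers
ranging over $\HS$. For $\tau_1,\dots,\tau_k\in\HS$ and
$\gamma\in\Gamma$,
\begin{gather}
\fN\vDash\phi(\tau_1^G,\dots,\tau_k^G)\iff
\bv{\phi(\tau_1,\dots,\tau_k)}\in G,\label{truth}\\
\bv{\phi(\gamma\tau_1,\dots,\gamma\tau_k)}=
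\gamma\bv{\phi(\tau_1,\dots,\tau_k)}.\label{symmetry}
\end{gather}
Two further standard facts will be used.
\begin{itemize}
\item[(F1)] If $T\in M$ is a $\Gamma$-invariant subset of $\HS$, then
$\{\tau^G\mid\tau\in T\}$ has a name in $\HS$ fixed by $\Gamma$, namely
the constant function on $T$ with value $I$.
\item[(F2)] If $\la\tau_z\mid z\in Z\ra\in M$ is a family of names in
$\HS$, all fixed by the same $K\in\cK$, then the function
$z\mapsto\tau_z^G$ belongs to $\fN$.
\end{itemize}

\subsection{The generic ultrapower and standard parts}

Define
\[
\cU=\{X\in\cP(I)^M\mid\rho(X)\in G\}.
\]
This is an ultrafilter in the algebra $\cP(I)^M$, and $\cU\cap\bbB=G$.
A condition $p$ forces that $X\in\cU$ iff $p\subseteq\rho(X)$.

\begin{definition}
For $T\in M$ and a function $f:I\to\cP(T)$ in $M$, the \emph{standard
part} of $f$ is the set
\[
\sh(f)=\bigl\{z\in T\;\big|\;\{i\in I\mid z\in f(i)\}\in\cU\bigr\}.
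\]
\end{definition}

Thus $\sh(f)$ consists of the standard elements of the set represented
by $f$ in the ultrapower of $M$ by $\cU$. Since $\cU$ is an
ultrafilter, we have the following instance of \L o\'s's Theorem: for
each finite $t\subseteq T$,
\begin{equation}\label{los}
\{i\in I\mid f(i)\cap t=\sh(f)\cap t\}\in\cU.
\end{equation}
The ultrafilter $\cU$ need not belong to $\fN$. The next proposition
describes standard parts that do give sets in $\fN$.

\begin{proposition}[Equivariant Standard Part]\label{sp}
Let $K\in\cK$, and let $T\in M$ be a $K$-invariant subset of $\HS$.
Suppose that $f:I\to\cP(T)$ belongs to $M$ and
\[
f(\gamma i)=\{\gamma\tau\mid\tau\in f(i)\}
\quad\text{for all }\gamma\in K,\ i\in I.
\]
Then $\{\tau^G\mid\tau\in\sh(f)\}\in\fN$.
\end{proposition}

\begin{proof}
Put $X_\tau=\{i\mid\tau\in f(i)\}$, and let $\sigma$ be the name with
domain $T$ and $\sigma(\tau)=\rho(X_\tau)$. For $\gamma\in K$ we have
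$X_{\gamma\tau}=\gamma X_\tau$, and so
$\sigma(\gamma\tau)=\gamma\rho(X_\tau)=(\gamma\sigma)(\gamma\tau)$.
Hence $K$ fixes $\sigma$, and $\sigma\in\HS$. The value $\sigma^G$ is
the required set.
\end{proof}

Taking canonical names for the elements of $T$, we get a special case.

\begin{corollary}\label{spcheck}
If $f:I\to\cP(Z)$ belongs to $M$ and is constant on the cosets of some
$K\in\cK$, then $\sh(f)\in\fN$.
\end{corollary}

\begin{proof}[Proof of Theorem~\ref{general}]
In $\fN$, let $F$ be a proper filter on a set $S$, and let $P=\cP(S)$.
Fix names $\dot F,\dot S,\dot P\in\HS$ for them, and $K\in\cK$ that
fixes all three. The set $T=\dom\dot P$ is $K$-invariant, and each
member of $P$ is $\tau^G$ for some $\tau\in T$. The condition
\[
p=\bv{\dot F\text{ is a proper filter on }\dot S}
\]
belongs to $G$ and is $K$-invariant. Call a subset of $S$
\emph{positive} if it meets every member of $F$.

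We now work in $M$. For finite sets $s\subseteq t\subseteq T$ let
\[
c(t,s)=p\cap\bv{\bigl(\dot S\cap\textstyle\bigcap_{\tau\in s}\tau\bigr)
\setminus\bigcup_{\tau\in t\setminus s}\tau\ \text{ is positive}}.
\]
It is provable in $\ZF$ that, for a proper filter, the whole set is
positive, and a union of two sets is positive iff one of them is.
Finite joins in $\bbB$ are unions, so
\begin{equation}\label{split}
c(\emptyset,\emptyset)=p,\qquad
c(t,s)=c(t\cup\{\tau\},s)\,\cup\,c(t\cup\{\tau\},s\cup\{\tau\})
\end{equation}
whenever $\tau\in T\setminus t$. For $i\in p$ define
\[
q(i)=\{u\subseteq T\mid i\in c(t,u\cap t)
\text{ for all finite }t\subseteq T\}.
\]
By~\eqref{split}, the sets $\{u\subseteq T\mid i\in c(t,u\cap t)\}$ are
nonempty and decrease as $t$ increases. They are closed in the compact
space $2^T$. Therefore $q(i)\neq\emptyset$.

For $\gamma\in K$, equation~\eqref{symmetry} gives
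$c(\gamma t,\gamma s)=\gamma c(t,s)$. Hence $u\in q(i)$ implies
$\gamma u\in q(\gamma i)$. Choose one index $i$ in each coset
$Ki\subseteq p$, choose $f(i)\in q(i)$ for it, and put
$f(\gamma i)=\gamma f(i)$ for $\gamma\in K$. This is well defined
because $K$ acts freely on $I$. For $i\notin p$ let $f(i)=\emptyset$.
The function $f$ satisfies the hypothesis of Proposition~\ref{sp}, and
$f(i)\in q(i)$ for all $i\in p$.

Returning to $M[G]$, let $u=\sh(f)$ and
$U=P\cap\{\tau^G\mid\tau\in u\}$. Then $U\in\fN$. For each finite
$t\subseteq T$ we have
\[
p\cap\{i\mid f(i)\cap t=u\cap t\}\subseteq c(t,u\cap t).
\]
The left side is in $\cU$ by~\eqref{los}. So
$c(t,u\cap t)\in\cU\cap\bbB=G$. Every member of $U$ has a name in $u$,
and every member of $P\setminus U$ has a name in $T\setminus u$.
By~\eqref{truth} we conclude that
\[
(S\cap Y_1\cap\dots\cap Y_m)\setminus(Z_1\cup\dots\cup Z_n)
\quad\text{is positive}
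\]
whenever $Y_1,\dots,Y_m\in U$ and $Z_1,\dots,Z_n\in P\setminus U$
($m,n\ge0$).

Positive sets are nonempty. It follows that $\emptyset\notin U$, that
$U$ contains each $Z\in P$ which includes the intersection of two
members of $U$, and that $U$ contains $Z$ or $S\setminus Z$ for each
$Z\in P$. If $Z\in F$, then $S\setminus Z$ is not positive, so
$Z\in U$. Thus $U$ is, in $\fN$, an ultrafilter that includes~$F$.
\end{proof}

\section{Consistency of $\ADC+\PIT+\NI$}\label{modelA}

We prove three lemmas about $\fN$ for general $\Gamma$ and $\cK$, and
then specify the group. Cardinal arithmetic is computed in $M$.

\subsection{The reals of $\fN$}

For $K\in\cK$ let
\[
\bbB_K=\{b\in\bbB\mid\gamma b=b\text{ for all }\gamma\in K\},
\qquad\mu_K=2^{|\Gamma/K|+\aleph_0}.
\]
Since $K$ is normal, $\bbB_K$ is a $\Gamma$-invariant subalgebra of
$\bbB$. Its members are unions of cosets of $K$. Hence the set
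$\Sigma_K$ of all sequences $s:\bbN\to\bbB_K$ in $M$ has cardinality at
most $\mu_K$. For $s\in\Sigma_K$ let $\dot y_s$ be the name with
$\dot y_s(\check n)=s(n)$ for $n\in\bbN$, and put
$R_K=\{\dot y_s^G\mid s\in\Sigma_K\}$.

\begin{lemma}\label{reals}
The family $\la R_K\mid K\in\cK\ra$ belongs to $\fN$. Moreover:
\begin{enumerate}
\item In $\fN$, each $R_K$ is a surjective image of the ordinal
$\mu_K$, and $\cP(\bbN)=\bigcup_{K\in\cK}R_K$.
\item If $\theta$ is a cardinal of $M$ greater than every $\mu_K$, then
$\fN$ contains no injection of $\theta$ into $\cP(\bbN)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each $\dot y_s$ with $s\in\Sigma_K$ is fixed by $K$, and the set of
these names is $\Gamma$-invariant. By (F1) and (F2), the family
$\la R_K\mid K\in\cK\ra$ is in $\fN$. By (F2), so is each of the
surjections $s\mapsto\dot y_s^G$ of $\Sigma_K$ onto $R_K$. If
$\tau\in\HS$ is fixed by $K$ and $\tau^G\subseteq\bbN$, then
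$s(n)=\bv{\check n\in\tau}$ defines a member of $\Sigma_K$
by~\eqref{symmetry}, and $\tau^G=\dot y_s^G$. This proves (1).

Let $g:\theta\to\cP(\bbN)$ have a name $\dot g\in\HS$ fixed by $K$. For
$\xi<\theta$ put $s_\xi(n)=\bv{\check n\in\dot g(\check\xi)}$. The map
$\xi\mapsto s_\xi$ belongs to $M$ and takes values in $\Sigma_K$. Hence
$s_\xi=s_\eta$ for some $\xi\ne\eta$, and then $g(\xi)=g(\eta)$.
\end{proof}

By contrast, $\cP(\bbN)/\Fin$ can have long well-ordered subsets.

\begin{lemma}\label{classes}
Let $\theta$ be an infinite ordinal, and let
$\la\pi_\alpha\mid\alpha<\theta\ra\in M$ be a sequence of homomorphisms
$\Gamma\to\Fin$. Assume that the kernel of each $\pi_\alpha$ includes a
member of $\cK$, and that $(\pi_\alpha,\pi_\beta)$ maps $\Gamma$ onto
$\Fin\times\Fin$ whenever $\alpha\ne\beta$. Then $\fN$ contains an
injection of $\theta$ into $\cP(\bbN)/\Fin$.
\end{lemma}

\begin{proof}
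Let $X_{\alpha,n}=\{i\mid n\in\pi_\alpha(i)\}$. The set
$x_\alpha=\sh(\pi_\alpha)\subseteq\bbN$ has the name $\dot x_\alpha$
given by $\dot x_\alpha(\check n)=\rho(X_{\alpha,n})$. The translate
$\gamma X_{\alpha,n}$ equals $X_{\alpha,n}$ if
$n\notin\pi_\alpha(\gamma)$, and $I\setminus X_{\alpha,n}$ otherwise.
Consequently $\dot x_\alpha\in\HS$ and
\[
(\gamma\dot x_\alpha)^G=x_\alpha\,\triangle\,\pi_\alpha(\gamma).
\]
So the values of the names $\gamma\dot x_\alpha$, $\gamma\in\Gamma$,
form the $=^*$-class $[x_\alpha]$. By (F1) and (F2), the function
$\alpha\mapsto[x_\alpha]$ is in $\fN$.

Let $\alpha\ne\beta$. A \emph{cylinder} in $\Fin\times\Fin$ is the set
of all pairs whose coordinates have prescribed intersections with some
$\{0,\dots,k-1\}$. It is a coset of a subgroup of finite index, so the
finite unions of cylinders form a minimal algebra. For each $m$, the
cylinders that make the two coordinates differ at a specified $n>m$ are
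predense in this algebra. Take preimages under
$(\pi_\alpha,\pi_\beta)$. By Lemma~\ref{predense} and the genericity of
$G$, the preimage of one of these cylinders is in $\cU$. Hence
$x_\alpha$ and $x_\beta$ differ above $m$. As $m$ was arbitrary,
$[x_\alpha]\ne[x_\beta]$.
\end{proof}

\subsection{Dependent Choice}

Let $\bbB_\cK=\bigcup_{K\in\cK}\bbB_K$. This subalgebra of $\bbB$
contains the Boolean value of every formula with parameters from $\HS$.
The following is a variant of a standard preservation lemma; compare
Karagila~\cite{Ka}.

\begin{lemma}\label{dc}
Assume that the following hold in $M$ for a regular uncountable
cardinal $\lambda$: the family $\cK$ is closed under intersections of
fewer than $\lambda$ members, and every antichain in $\bbB_\cK$ has
size less than $\lambda$. Then $\fN$ satisfies $\ADC$.
\end{lemma}

\begin{proof}
We first show, in $M$, that every $S\subseteq\bbB_\cK$ has a subset of
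size less than $\lambda$ with the same join. Let $D$ be a maximal
antichain among the nonempty elements of $\bbB_\cK$ that lie below
members of $S$. As $|D|<\lambda$, one $K\in\cK$ fixes all members of
$D$, and so $d=\bigvee D\in\bbB_\cK$. For $b\in S$ the set
$b\setminus d$ is in $\bbB_\cK$, so it is empty by the maximality of
$D$. It remains to choose a member of $S$ above each member of $D$.

In $\fN$, let $R$ be a relation on a set $A$ such that each element has
an $R$-successor, and let $a\in A$. Fix names
$\dot R,\dot A,\dot a\in\HS$. For each $\tau\in\HS$, the preceding
paragraph gives in $M$ a set $W_\tau\subseteq\HS$ of size less than
$\lambda$ with
\[
\bv{\exists y\in\dot A\ (\tau\,\dot R\,y)}=
\bigvee_{\sigma\in W_\tau}
\bv{\sigma\in\dot A\wedge\tau\,\dot R\,\sigma}.
\]
Closing off in $\omega$ steps, we obtain in $M$ a set $T\subseteq\HS$
of size less than $\lambda$ that contains $\dot a$ and includes such a
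$W_\tau$ for each $\tau\in T$. One $K\in\cK$ fixes all members of $T$.
By (F2), the set $A'=A\cap\{\tau^G\mid\tau\in T\}$ belongs to $\fN$ and
is well-orderable there. It contains $a$, and by genericity each of its
elements has an $R$-successor in $A'$. Taking least successors gives an
infinite $R$-chain in $\fN$ that starts at $a$.
\end{proof}

\subsection{The first model}

In $M$, let $\theta=(2^{\aleph_0})^+$ and
\[
\Gamma=\bigoplus_{\alpha<\theta}\Fin,
\]
with coordinate projections $\pi_\alpha$. The index set can thus be
identified with the set of finite subsets of $\theta\times\bbN$. Let
$\cK$ consist of the groups
\[
K_E=\{\gamma\mid\pi_\alpha(\gamma)=\emptyset
\text{ for all }\alpha\in E\},
\]
where $E\subseteq\theta$ is at most countable.

The model $\fN$ satisfies $\PIT$ by Theorem~\ref{general}.

The group $\Gamma$ is abelian, so in $M$ there is a
translation-invariant finitely additive probability measure on
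$\cP(I)$. Syndetic sets have positive measure, and therefore every
antichain in $\bbB$ is countable. The family $\cK$ is closed under
countable intersections. Lemma~\ref{dc} with $\lambda=\omega_1$ gives
$\ADC$.

Each quotient $\Gamma/K_E$ is at most countable, so
$\mu_{K_E}=2^{\aleph_0}<\theta$. By Lemmas~\ref{reals}(2)
and~\ref{classes}, in $\fN$ the ordinal $\theta$ injects into
$\cP(\bbN)/\Fin$ but not into $\cP(\bbN)$. Since $\cP(\bbN)$ and $\bbR$
are equipotent, $\NI$ holds.

\emph{Theorem \textbf{A} is proved.}\qed

\section{Models without uncountable sequences of reals}\label{collapse}

To make the sets $R_K$ countable we use nonabelian groups. The two
resulting models are analogues of the model of Feferman and
L\'evy~\cite{FL} and the model of Jech~\cite{J2}.

\subsection{Groups that collapse cardinals}

For an infinite set $X$ of \emph{letters}, let $W(X)$ be the group
generated by $X$ subject to the relations $\xi^2=1$ for $\xi\in X$. Its
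elements are the \emph{reduced words}, that is, the finite sequences of
letters in which consecutive letters are distinct. It has cardinality
$|X|$.

\begin{lemma}\label{words}
Suppose that in $M$ there is a surjective homomorphism
$\pi:\Gamma\to W(X)$ whose kernel includes a member of $\cK$. Then $X$
is countable in $\fN$.
\end{lemma}

\begin{proof}
Let $C_w$ be the set of reduced words that begin with $w$. For a
reduced word $v$ and a letter $\xi$,
\[
vC_\xi=\begin{cases}
C_{v\xi}&\text{if $v$ does not end with }\xi,\\
W(X)\setminus C_v&\text{if $v$ ends with }\xi.
\end{cases}
\]
In the second case this holds because multiplication by $v$ maps the
complement of $C_\xi$ onto $C_v$. So the algebra $\cA$ generated by the
sets $C_w$ is also generated by the translates of the sets $C_\xi$, and
is translation-invariant. Each $C_\xi$ is syndetic, since
$C_\xi\cup\xi C_\xi=W(X)$. Hence each $C_w$ is syndetic.

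Suppose that $v\in Y$, where $Y$ is a Boolean combination of
$C_{w_1},\dots,C_{w_m}$. If the letter $\xi$ occurs in none of
$v,w_1,\dots,w_m$, then $C_{v\xi}\subseteq Y$. Thus $\cA$ is minimal.
It also follows that, for each letter $\eta$, the sets $C_w$ such that
$\eta$ occurs in $w$ are predense in $\cA$. By Lemma~\ref{predense} and
genericity, $\pi^{-1}[C_w]\in\cU$ for one of these $w$.

Regard each word $\pi(i)$ as a subset of $\bbN\times X$, and let
$e=\sh(\pi)$. Then $e\in\fN$ by Corollary~\ref{spcheck}. It is a
partial function from $\bbN$ to $X$ by~\eqref{los}. If
$\pi^{-1}[C_w]\in\cU$, then $w\subseteq e$. Therefore $e$ is onto $X$.
\end{proof}

\subsection{The second model}

In $M$, let $\kappa_0=\aleph_0$, $\kappa_{n+1}=2^{\kappa_n}$ and
$\theta=\sup_n\kappa_n$. Take
\[
\Gamma=\bigoplus_{n\in\bbN}W(\kappa_n),
\]
and let $\cK$ consist of the groups $K_n$ of elements whose coordinates
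below $n$ are trivial. Again $\fN$ satisfies $\PIT$.

The kernel of the $n$th projection includes $K_{n+1}$, so each
$\kappa_n$ is countable in $\fN$ by Lemma~\ref{words}. We have
$|\Gamma/K_n|\le\kappa_n$, and hence $\mu_{K_n}\le\kappa_{n+1}$. By
Lemma~\ref{reals}, $\la R_{K_n}\mid n\in\bbN\ra$ is in $\fN$ a sequence
of countable sets with union $\cP(\bbN)$.

By the same lemma $\theta$ does not inject into $\cP(\bbN)$ in $\fN$.
All smaller ordinals are countable there, so every well-orderable set
of reals is countable.

\emph{Theorem \textbf{B} is proved.}\qed

\subsection{The third model}

Let $\kappa$ be inaccessible in $M$. Take
\[
\Gamma=\bigoplus_{\alpha<\kappa}\bigl(W(\omega+\alpha)\times\Fin\bigr),
\]
and let $\cK$ consist of the groups $K_\alpha$, $\alpha<\kappa$, of
elements whose coordinates below $\alpha$ are trivial. Then $\fN$
satisfies $\PIT$, and $\mu_{K_\alpha}<\kappa$ for all $\alpha$.

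By Lemma~\ref{words}, all ordinals below $\kappa$ are countable in
$\fN$. By Lemma~\ref{reals}(2), $\kappa$ does not inject into
$\cP(\bbN)$ there. Hence $\kappa=\omega_1^{\fN}$, and every
well-orderable set of reals in $\fN$ is countable. By
Lemma~\ref{classes}, $\kappa$ injects into $\cP(\bbN)/\Fin$, so $\NI$
holds.

For $\ADC$ we verify in $M$ the hypotheses of Lemma~\ref{dc} with
$\lambda=\kappa$. The first holds because $\kappa$ is regular. For the
second, let $D$ be a maximal antichain in $\bbB_\cK$. For each nonempty
$b\in\bbB_\cK$ choose $d(b)\in D$ that meets $b$. The algebras
$\bbB_{K_\alpha}$ increase with $\alpha$ and have size less than
$\kappa$. So there is a limit ordinal $\delta<\kappa$ such that
\[
\cA=\bigcup_{\alpha<\delta}\bbB_{K_\alpha}
\]
is closed under the function $d$. The algebra $\cA$ is minimal, and
$D\cap\cA$ is predense in it. By Lemma~\ref{predense},
$\bigvee(D\cap\cA)=I$. Since $D$ is an antichain, $D\subseteq\cA$, and
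so $|D|<\kappa$.

Assume finally that $H\in M$ is a nonprincipal $\kappa$-complete
ultrafilter on $\kappa$, and let $H^*$ be the filter it generates in
$\fN$. Consider a sequence $\la X_n\mid n\in\bbN\ra\in\fN$ of subsets
of $\kappa$, with a name $\dot X\in\HS$ fixed by $K$. The map
\[
\xi\mapsto\la\,\bv{\check\xi\in\dot X(\check n)}\mid n\in\bbN\,\ra
\]
belongs to $M$ and sends $\kappa$ into $\Sigma_K$, so it is constant on
some $Y\in H$. Each $X_n$ then includes $Y$ or is disjoint from $Y$. It
follows that $H^*$ is a countably complete nonprincipal ultrafilter on
$\omega_1$ in~$\fN$.

\emph{Theorem \textbf{C} is proved.}\qed

\section{Final Remarks}

\subsection{Open problems}
The arguments above do not settle the following questions.

(1) Is $\ZF+\ADC+\PIT$ consistent with the statement that every
uncountable set of reals has a perfect subset? Is it at least
consistent with the absence of Bernstein sets?

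(2) Does $\ZF+\ADC+\PIT$ prove that there is an infinite maximal almost
disjoint family of subsets of $\bbN$?

\subsection{Topological dynamics}
The algebra $\bbB$ is isomorphic to the algebra of clopen subsets of
the universal minimal flow of the discrete group $\Gamma$, which was
studied by Balcar and Fran\v ek~\cite{BF}. The selection in the proof
of Theorem~\ref{general} is a form of the known fact that every
extension of this flow has an equivariant continuous section.
Lemma~\ref{predense} corresponds to the fact that homomorphisms between
minimal flows are semi-open.

The link between $\PIT$ and dynamics is due to Blass~\cite{Bl}, who
characterized the permutation models of $\PIT$ in terms of extreme
amenability. Our groups are not required to have any fixed-point
property, because the forcing supplies a generic point of the universal
minimal flow.

\subsection{Nonstandard set theories}
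Hrbacek~\cite{Hr} proved that the theories $\mathbf{IST}$ and
$\mathbf{BST}$, with $\AC$ deleted, are conservative extensions of
$\ZF+\PIT$. By Theorem~A, full Idealization and Standardization
therefore do not produce a Vitali set or a discontinuous additive
function, even in the presence of $\ADC$.

The definable hyperreal field of Herzberg, Kanovei, Katz and
Lyubetsky~\cite{HKKL} is built on the assumption that some nonprincipal
ultrafilter on $\bbN$ has a well-orderable base. Such a base is
uncountable, so by Theorems~B and~C this assumption follows neither
from $\PIT$ nor, granted an inaccessible, from $\PIT+\ADC$.

\section{Conclusion}

Compactness arguments and dependent choices, taken together, do not
select a point from each coset of $\bbQ$. In the model of Theorem~A the
Hahn--Banach Theorem, the Baire Category Theorem and ultrapowers by
nonprincipal ultrafilters on $\bbN$ are all available. Nevertheless
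every solution of Cauchy's functional equation in that model is linear,
and every linear operator between Banach spaces is bounded. This
combination has the consistency strength of $\ZF$.

\end{document}
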